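\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\Tail}{Tail}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}

\theoremstyle{plain}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}

\title[Stability of the nonlocal Harnack inequality]{Stability and characterization of the Harnack inequality for nonlocal problems with general kernels}
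\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider nonlocal energies with growth $p\in(1,\infty)$ whose kernel is a symmetric measure on $\R^n\times\R^n$, $n\ge2$. No pointwise bound, homogeneity or translation invariance is imposed. The kernel is required to have positive order, meaning that the long-range interactions of a ball are small compared with its capacity. We prove that the Harnack inequality is stable: if it holds for one kernel, then it holds for all comparable ones. We also characterize its validity by three conditions on capacities. When the energy is comparable to a Gagliardo seminorm, these conditions reduce to one explicit inequality for the kernel, and the Harnack inequality extends to minimizers with discontinuous potentials, with a tail adapted to the kernel. This solves a problem raised by M.~Cozzi and gives a nonlocal and nonlinear counterpart of the stability theorem of M.~Barlow and M.~Murugan.
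\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Our goal is to determine which nonlocal energies obey the Harnack inequality, and to show that the answer depends only on the size of the interaction kernel. We start with an informal account.

\subsection{Overview of the results}

Let $n\ge2$ and $p\in(1,\infty)$. Given a symmetric kernel $K\ge0$ and a bounded, possibly discontinuous, potential $F$, consider the functional
\begin{equation}\label{model}
\iint|u(x)-u(y)|^pK(x,y)\,dx\,dy+\int F(x,u(x))\,dx.
\end{equation}
M.~Cozzi \cite{C17} proved that its minimizers are H\"older continuous if $K$ is bounded above by a multiple of $|x-y|^{-n-sp}$ and is comparable to this function near the diagonal. For the Harnack inequality he needed the comparability to hold everywhere. In the comments to \cite[Theorem 2.5]{C17} he asked what happens for more general kernels, and suggested using a tail term built on $K$. We address the following form of the problem:
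\begin{center}\itshape
For which kernels does the Harnack inequality hold?\\
Does it survive when the kernel is replaced by a comparable one?
\end{center}

We answer both questions for all kernels of \emph{positive order}. This assumption plays the role of the inequality $s>0$. It allows for singular measures, for weights, and for orders that change with the point and with the scale. In this class, the Harnack inequality for one kernel implies the Harnack inequality and the H\"older estimate for every comparable kernel. Moreover, it is equivalent to three conditions: a doubling property of the capacity, a Poincar\'e inequality, and a bound on the concentration of long-range interactions.

If the energy is comparable to the $p$-th power of the $W^{s,p}$ seminorm, as in \cite{C17}, the first two conditions are automatic. The Harnack inequality then holds \emph{if and only if} there are $C,\gamma>0$ such that
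\begin{equation}\label{introcrit}
\int_{B_\rho(x_0)}K(x,z)\,dx\le C\Big(\frac\rho r\Big)^{n-sp+\gamma}\int_{B_r(x_0)}K(x,z)\,dx
\end{equation}
for $\rho\le r/4$ and a.e.~$z\notin B_{2r}(x_0)$. Thus the global lower bound of \cite{C17} is not necessary, and when $sp\le n$ it cannot simply be dropped.

\subsection{Motivations and earlier work}

Moser's theorem \cite{M61} can be read as a stability statement: the Harnack inequality passes from the Laplacian to all comparable Dirichlet forms. Whether the same is true when one starts from an arbitrary local form was open for a long time. After a result of R.~Bass \cite{B13} under additional growth conditions, M.~Barlow and M.~Murugan \cite{BM18} gave a positive answer on manifolds and graphs with bounded geometry. Their proof relies on locality and on linear tools such as Green functions.

For kernels pointwise comparable to $|x-y|^{-n-sp}$, Harnack inequalities are due to R.~Bass and D.~Levin \cite{BL02}, M.~Kassmann \cite{K11}, A.~Di Castro, T.~Kuusi and G.~Palatucci \cite{DKP14}, and M.~Cozzi \cite{C17}. H\"older estimates are now known for much wider classes of measures; see B.~Dyda and M.~Kassmann \cite{DK20} and, for nonlinear equations, L.~Schleef \cite{S26}. The Harnack inequality is more delicate, since it can fail for energies comparable to that of the fractional Laplacian \cite{BS05,BC10}.

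Two lines of work are closest to ours, and both concern $p=2$. K.~Bogdan and P.~Sztonyk \cite{BS05,BS07} characterized the Harnack inequality for translation invariant homogeneous kernels by a relative Kato condition. Inequality \eqref{introcrit} is a Morrey-type version of that condition. Z.-Q.~Chen, T.~Kumagai and J.~Wang \cite{CKW20} proved the stability of the stronger \emph{parabolic} Harnack inequality on metric measure spaces. In \cite{CKW19} they obtained stability results for the elliptic one under additional conditions on the kernel, formulated in terms of a given scale function. To our knowledge, stability under the sole assumption of positive order is new even for $p=2$, and no necessary and sufficient condition was available for $p\ne2$.

\subsection{Outline of the argument}

A general kernel has no relation with the Lebesgue measure, so we measure all sets by their capacity.

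We first extract the three conditions from the Harnack inequality. Doubling comes from computing the flux of a capacitary potential across an annulus. This also gives a growth lemma, which yields the Poincar\'e inequality when a potential is tested against a truncation. For the third condition we solve the equation in nested balls, with the indicator function of a distant set as exterior datum. If these solutions did not decay with the radius, each would exceed the next by a fixed amount outside a set of small capacity, and the increments would add up to more than the supremum. None of these steps uses linearity.

For the converse we perform a De Giorgi iteration. Lipschitz cut-off functions may have far too much energy, so we replace them by obstacles. These are built from the capacitary potentials of the level sets of the minimizer itself, and are placed in a thin layer where the minimizer has little energy. The layer and the third condition together provide the gain that is usually supplied by the Sobolev inequality.

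The truncation technique behind the obstacles is due to V.~Maz'ya \cite{Maz}. The idea that Poincar\'e and capacity bounds can replace cut-off Sobolev inequalities appears, for local energies, in work of S.~Eriksson-Bique \cite{EB26}. The use of a logarithmic estimate and the control of the tail by the supremum follow \cite{DKP14,DKP16,C17}. The final selection of a point is the classical one of Krylov and Safonov \cite{KS80}.

\section{The setting and the main theorems}\label{mainsec}

Fix $n\ge2$ and $p\in(1,\infty)$. A \emph{kernel} is a symmetric $\sigma$-finite Borel measure $J$ on $\{(x,y)\in\R^n\times\R^n:x\ne y\}$ such that $J(N\times\R^n)=0$ whenever $N$ is Lebesgue negligible. In \eqref{model}, $dJ=K\,dx\,dy$. We write $J(E,Z):=J(E\times Z)$ and
\[
Du(x,y):=u(x)-u(y),\qquad \E_U(u):=\iint_{U\times U}|Du|^p\,dJ,\qquad \E:=\E_{\R^n}.
\]
For a measurable set $U$, let $\Cc_U:=\R^{2n}\setminus(U^c\times U^c)$. As in \cite{C17}, we work with functions of finite energy on $\Cc_U$. The space $\W(U)$ consists of the measurable $u:\R^n\to\R$ with $\iint_{\Cc_U}|Du|^p\,dJ<\infty$, and $\W_0(U)$ of those which also vanish a.e.~outside $U$. Set $\Phi(t):=|t|^{p-2}t$ and
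\[
\langle Lu,\varphi\rangle:=\iint\Phi(Du)\,D\varphi\,dJ.
\]
A function $u\in\W(U)$ is \emph{harmonic} in $U$ if $\langle Lu,\varphi\rangle=0$ for all $\varphi\in\W_0(U)$. It is \emph{superharmonic} if $\langle Lu,\varphi\rangle\ge0$ for all non-negative $\varphi\in\W_0(U)$, and \emph{subharmonic} if $-u$ is superharmonic.

The \emph{capacity} of $E\subset U$ is
\[
\capa(E,U):=\inf\big\{\E(f):f\in\W_0(U),\ f\ge1\text{ a.e. in }E\big\}.
\]
If $B$ is a ball and $\lambda B$ denotes its concentric dilation, we put
\[
\capa_B(E):=\capa(E\cap B,2B),\qquad\capa(B):=\capa(B,2B).
\]

All conditions below come with a range $R_0\in(0,\infty]$: they are imposed, or asserted, only when every ball that occurs in them has radius less than $R_0$. In the conclusion of a result, $R_0$ may be divided by a constant depending on the constants in the hypotheses. If $R_0=\infty$, all statements are global.

Throughout the paper we assume that
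\begin{equation}\label{standing}
0<\capa(E,B)<\infty\qquad\text{for every ball $B$ and every $E\Subset B$ with }|E|>0.
\end{equation}
This is a purely qualitative requirement. The upper bound holds if compactly supported Lipschitz functions have finite energy. The lower bound is necessary for any Harnack inequality, since functions of zero energy are harmonic.

\begin{definition}
The kernel $J$ has \emph{positive order} if for every $\eps>0$ there is $M(\eps)\ge4$ such that, for all balls $B$,
\begin{equation}\label{O}\tag{O}
J\big(2B,(M(\eps)B)^c\big)\le\eps\capa(B).
\end{equation}
It satisfies the \emph{Harnack inequality} if there is $H\ge1$ such that
\begin{equation}\label{H}\tag{H}
\sup_Bu\le H\inf_Bu
\end{equation}
for every ball $B$ and every $u$ which is non-negative in $\R^n$ and harmonic in $2B$.
\end{definition}

Since $\capa(B)\ge J(B,(2B)^c)$, condition \eqref{O} holds whenever $J(2B,(MB)^c)/J(B,(2B)^c)$ tends to zero uniformly as $M\to\infty$.

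Our first result is the following.

\begin{theorem}[\bfseries Stability]\label{stabthm}
Let $J$ be a kernel of positive order that satisfies the Harnack inequality. If $J'$ is a kernel such that
\begin{equation}\label{comparable}
\Lambda^{-1}J\le J'\le\Lambda J,
\end{equation}
then $J'$ satisfies the Harnack inequality, with a constant depending only on $n$, $p$, $H$, $M(\cdot)$ and $\Lambda$.
\end{theorem}

We obtain it from a characterization.

\begin{theorem}[\bfseries Characterization]\label{charthm}
A kernel $J$ satisfies \eqref{O} and \eqref{H} if and only if there are constants $C_0\ge1$, $A\ge4$ and $\gamma>0$ for which the following three conditions hold.

\smallskip\noindent\emph{Doubling.} For every ball $B$ and every $E\subset B$,
\begin{equation}\label{C1}\tag{C1}
\capa(2B)\le C_0\capa(B),\qquad\capa(E,2B)\le C_0\capa(E,4B).
\end{equation}
\emph{Poincar\'e inequality.} For every ball $B$ and every measurable $f$,
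\begin{equation}\label{C2}\tag{C2}
\min\big\{\capa_B(\{f\le0\}),\capa_B(\{f\ge1\})\big\}\le C_0\,\E_{AB}(f).
\end{equation}
\emph{Non-concentration.} For concentric balls with $\rho\le r/4$, and all $E\subset B_\rho$ and $Z\subset B_{2r}^c$,
\begin{equation}\label{C3}\tag{C3}
J(E,Z)\le C_0\Big(\frac\rho r\Big)^\gamma\frac{J(B_r,Z)}{\capa(B_r)}\,\capa(E,B_{2\rho}).
\end{equation}
The constants on each side of the equivalence depend only on $n$, $p$ and those on the other side.
\end{theorem}

The sufficiency of these conditions holds in a stronger form. Let $J'$ satisfy \eqref{comparable}, and let $F$ be a bounded function such that $F(\cdot,v(\cdot))$ is measurable for every measurable $v$. We call $u\in\W(\Omega)$ a \emph{minimizer} in a bounded open set $\Omega$ if it minimizes
\[
\iint_{\Cc_\Omega}|Dv|^p\,dJ'+\int_\Omega F(x,v(x))\,dx
\]
among all $v\in u+\W_0(\Omega)$. For $F=0$ the minimizers are the $J'$-harmonic functions. For $F\ne0$ the Lebesgue measure enters the problem, and in this case only we assume that, for some $\sigma>0$,
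\begin{equation}\label{V}
|E|\le C_0r^\sigma\capa(E,B_{2r})\qquad\text{for every ball $B_r$ and every }E\subset B_r.
\end{equation}
We set $\F(r):=(r^\sigma\|F\|_\infty)^{1/p}$. The tail adapted to $J$ is
\[
\Tail(f;B):=\left[\frac1{\capa(B)}\iint_{B\times(2B)^c}|f(y)|^{p-1}\,dJ(x,y)\right]^{\frac1{p-1}}.
\]

\begin{theorem}[\bfseries H\"older continuity and Harnack inequality for minimizers]\label{minthm}
Assume \eqref{C1}, \eqref{C2} and \eqref{C3}, as well as \eqref{V} if $F\neq0$. Let $u$ be a minimizer in $\Omega$. Then $u$ is locally bounded in $\Omega$ and, for concentric balls with $B_{2r}\Subset\Omega$ and $\rho\le r$,
\begin{equation}\label{holder}
\osc_{B_\rho}u\le C\Big(\frac\rho r\Big)^\alpha\Big(\|u\|_{L^\infty(B_{2r})}+\Tail(u;B_r)+\F(r)\Big).
\end{equation}
If $u\ge0$ in $B_{4r}\subset\Omega$, then
\begin{equation}\label{harnack}
\sup_{B_r}u\le C\Big(\inf_{B_r}u+\Tail(u_-;B_{2r})+\F(r)\Big).
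\end{equation}
The constants $C$ and $\alpha>0$ depend only on $n$, $p$, $\Lambda$, $C_0$, $A$, $\gamma$ and $\sigma$.
\end{theorem}

We now specialize to the usual fractional scale. Given $s\in(0,1)$, we say that $J$ has \emph{order $s$} if, for some $\Lambda_0\ge1$,
\begin{gather}
J\big(\{(x,y):x\in E,\ |x-y|\ge t\}\big)\le\Lambda_0t^{-sp}|E|\qquad\text{for all $E\subset\R^n$ and $t>0$},\label{K1}\\
[f]_{W^{s,p}(B)}^p\le\Lambda_0\,\E_{\Lambda_0B}(f)\qquad\text{for all balls $B$ and all measurable $f$}.\label{K2}
\end{gather}
All the kernels considered in \cite{C17} are of this type, and so are many singular measures.

\begin{theorem}[\bfseries Kernels of order $s$]\label{explthm}
A kernel of order $s$ satisfies the Harnack inequality if and only if there are $C,\gamma>0$ such that
\begin{equation}\label{crit}
J(B_\rho,Z)\le C\Big(\frac\rho r\Big)^{n-sp+\gamma}J(B_r,Z)
\end{equation}
for concentric balls with $\rho\le r/4$ and all $Z\subset B_{2r}^c$. In this case Theorem \ref{minthm} applies, with $\sigma=sp$ and with $\capa(B_r)$ comparable to $r^{n-sp}$.
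\end{theorem}

In particular, the Harnack inequality holds for every kernel of order $s$ when $sp>n$.

Kernels that violate \eqref{O} are not covered by our results. An example is $dJ=g(x)g(y)\,dx\,dy$, with $g$ positive and integrable. A function harmonic in a ball is constant there, so \eqref{H} holds, while \eqref{O} fails on small balls. Hence \eqref{O} cannot be omitted from Theorem \ref{charthm}. We do not know whether it can be omitted from Theorem \ref{stabthm}.

\smallskip

Sections \ref{notsec} and \ref{prepsec} contain notation and preparatory lemmas. In Section \ref{necsec} we derive the three conditions from the Harnack inequality. In Section \ref{sufsec} we prove Theorem \ref{minthm} and deduce Theorems \ref{stabthm} and \ref{charthm}. Section \ref{appsec} contains the proof of Theorem \ref{explthm} and two examples.

\section{Notation}\label{notsec}

All sets and functions are measurable. Inequalities between functions hold almost everywhere, and suprema and infima of functions are essential ones. We write $f\wedge g$ and $f\vee g$ for the minimum and the maximum, and $f_\pm:=(\pm f)\vee0$. The radius of a ball named $B$ is $r$. The letters $C$ and $c$ denote large and small positive constants, which depend on $n$, $p$ and the constants in the hypotheses in force, and may change from line to line.

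Three elementary facts will be used repeatedly. First,
\[
J(E,U^c)\le\capa(E,U),
\]
so that $\Tail(1;B)\le1$. Second, $\E(\sup_if_i)\le\sum_i\E(f_i)$, so that capacity is countably subadditive. Third, if $\varphi=(f+g)_+$ at two points $x$ and $y$, then
\begin{equation}\label{theta}
D\varphi=\theta\,(Df+Dg)\quad\text{at $(x,y)$, for some }\theta\in[0,1].
\end{equation}

A set $E$ is \emph{thick} in $B$ if $\capa_B(E)\ge\frac12\capa(B)$, and \emph{thin} in $B$ if $\capa_B(E)\le\frac12\capa(B)$. By subadditivity, the complement of a thin set is thick.

\section{Some preparatory results}\label{prepsec}

We begin with two numerical inequalities, to be used together with \eqref{theta}.

\begin{lemma}\label{numlem}
Let $a,b\in\R$, $\theta\in[0,1]$ and $z=\theta(a+b)$. Then
\begin{equation}\label{num1}
\min\big\{\Phi(a)z,\ |a|^p-|a-z|^p\big\}\ge c|z|^p-C|b|^p.
\end{equation}
Moreover $(\Phi(a)+\Phi(b))z\ge0$ and, for every $\eta>0$,
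\begin{equation}\label{num2}
|z|^p\le\eta|a|^p+C_\eta(\Phi(a)+\Phi(b))z.
\end{equation}
\end{lemma}

\begin{proof}
If $|a|\le2|b|$, all terms in \eqref{num1} are bounded by a multiple of $|b|^p$. Otherwise $z=ta$ with $t\in[0,3/2]$. On this interval the concave functions $t$ and $1-|1-t|^p$ are at least $ct^p$, and \eqref{num1} follows.

Since $a-z$ lies between $a$ and $-b$, we have $(\Phi(a)+\Phi(b))z\ge(\Phi(a)-\Phi(a-z))z\ge0$. By homogeneity and compactness, the middle expression is at least $c_\eta|z|^p$ when $|z|^p\ge\eta|a|^p$. This gives \eqref{num2}.
\end{proof}

Next we collect the basic facts of potential theory in our setting.

\begin{lemma}\label{potlem}
Let $U$ be a subset of a ball.
\begin{enumerate}
\item[(i)] If $g\in\W(U)$ and $0\le g\le1$, there is a function $0\le v\le1$ which is harmonic in $U$ and equals $g$ in $U^c$.
\item[(ii)] If $u$ is subharmonic in $U$, $v$ is superharmonic in $U$ and $u\le v$ in $U^c$, then $u\le v$.
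\item[(iii)] If $\capa(E,U)<\infty$, it is attained by a function $0\le e\le1$, called the \emph{potential of $E$ in $U$}. It is superharmonic in $U$ and subharmonic in $E^c$. For $t\in[0,1]$,
\begin{gather}
\langle Le,\varphi\rangle=t\capa(E,U)\qquad\text{if $\varphi\in\W_0(U)$ and $\varphi=t$ in $E$},\label{flux}\\
t^p\capa(\{e\ge t\}\cap U,U)\le\E(e\wedge t)\le t\capa(E,U).\label{level}
\end{gather}
\end{enumerate}
\end{lemma}

\begin{proof}
For the existence claims, truncate a minimizing sequence between $0$ and $1$. By Mazur's lemma in $L^2(U)$, suitable convex combinations converge a.e. Their limit is a minimizer, by convexity and Fatou's lemma.

For (ii), test with $\varphi=(u-v)_+$. The strict monotonicity of $\Phi$ gives $\E(\varphi)=0$, and then $\varphi=0$ by \eqref{standing}.

In (iii), let $\varphi\ge0$ and $\tau>0$. The function $e+\tau\varphi$ is a competitor if $\varphi\in\W_0(U)$. The function $(e-\tau\varphi)_+$ is a competitor if $\varphi\in\W_0(E^c)$, and its energy is at most $\E(e-\tau\varphi)$. Letting $\tau\to0$ gives the two differential inequalities. Thus $e$ is harmonic in $U\setminus E$, and testing with $\varphi-te$ gives \eqref{flux}. Finally, $\E(e\wedge t)\le\langle Le,e\wedge t\rangle$, which yields \eqref{level}.
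\end{proof}

The doubling condition allows us to change the reference ball. We will often use the next lemma without mention.

\begin{lemma}\label{changelem}
Assume \eqref{C1}. There is $\beta>0$ such that, if two balls satisfy $B\subset\lambda B'$ and $B'\subset\lambda B$, then
\[
\capa(B)\le C\lambda^\beta\capa(B'),\qquad\capa_B(E)\le C\lambda^\beta\capa_{B'}(E)\quad\text{for }E\subset B\cap B'.
\]
Moreover, $\capa(\lambda_1B,\lambda_2B)\le C(\lambda_1,\lambda_2)\capa(B)$ for $\lambda_1<\lambda_2$.
\end{lemma}

\begin{proof}
Choose $j$ with $\lambda\le2^j<2\lambda$. Then $2B'\subset2^{j+1}B$, and so $\capa(E,2B)\le C_0^j\capa(E,2^{j+1}B)\le C_0^j\capa(E,2B')$. This is the second inequality. Applying it to $E=B$ and to the balls $B$ and $2^jB'$, and using $\capa(2^jB')\le C_0^j\capa(B')$, gives the first one with a larger $\beta$. For the last claim, cover $\lambda_1B$ by boundedly many balls of radius $(\lambda_2-\lambda_1)r/2$ centered in it.
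\end{proof}

For a ball $Q$ and a function $f\ge0$, define
\[
\Nn_Q(f):=\sum_{i\in\Z}2^{ip}\capa_Q(\{f>2^i\}).
\]

\begin{lemma}\label{mazlem}
Let $Q$ be a ball and $f\ge0$.
\begin{enumerate}
\item[(i)] If \eqref{C2} holds and $\{f>0\}$ is thin in $Q$, then $\Nn_Q(f)\le C\E_{AQ}(f)$.
\item[(ii)] If $\Nn_Q(f)<\infty$, there is a non-negative $\psi\in\W_0(2Q)$ with $\psi\ge f$ in $Q$ and $\E(\psi)\le2^p\Nn_Q(f)$.
\item[(iii)] If a measure $\mu$ satisfies $\mu(E)\le\lambda\capa_Q(E)$ for all $E\subset Q$, then $\int_Qf^p\,d\mu\le2^p\lambda\,\Nn_Q(f)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f_i:=(f-2^{i-1})_+\wedge2^{i-1}$. In (i), the set $\{f_i=0\}$ is thick and $\{f\ge2^i\}$ is thin. Hence \eqref{C2}, applied to $2^{1-i}f_i$, gives $2^{ip}\capa_Q(\{f\ge2^i\})\le C\E_{AQ}(f_i)$. We sum over $i$ and use $\sum_i|Df_i|^p\le|Df|^p$.

For (ii), take $\psi:=\sup_i2^{i+1}e_i$, where $e_i$ is the potential of $\{f>2^i\}\cap Q$ in $2Q$. Then $\E(\psi\wedge k)\le2^p\Nn_Q(f)$ for all $k>0$. Thus $\psi$ is finite a.e., by \eqref{standing}, and it has the required properties. Claim (iii) follows from $f^p\le\sum_i2^{(i+1)p}\chi_{\{f>2^i\}}$.
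\end{proof}

\section{Consequences of the Harnack inequality}\label{necsec}

In this section $J$ satisfies \eqref{O} and \eqref{H}. We prove \eqref{C1}, \eqref{C2} and \eqref{C3}, in this order.

\subsection{Doubling}

The first step gives both the doubling property and a growth lemma.

\begin{proposition}\label{doubprop}
Condition \eqref{C1} holds. Moreover, there are $A\ge4$ and $c_0>0$ with the following property: if $u$ is non-negative in $\R^n$ and superharmonic in $AB$, and $\{u\ge1\}$ is thick in $B$, then $u\ge c_0$ in $2B$.
\end{proposition}

\begin{proof}
Let $M:=M(2^{-p-5})$ and let $E\subset B$ be thick. Denote by $e$ the potential of $E$ in $U:=4MB$, and set
\[
\kappa:=\capa(E,U)>0,\qquad S:=2MB\setminus2B,\qquad t:=\sup_Se,\qquad j:=J(2B,(MB)^c).
\]
The function $e$ is harmonic in $U\setminus\overline B$, and $S$ is connected because $n\ge2$. A chain of applications of \eqref{H} therefore gives
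\begin{equation}\label{eonS}
e\ge ct\quad\text{in }S.
\end{equation}
We claim that
\begin{equation}\label{kappaup}
\kappa\le Ct^{p-1}\capa(MB).
\end{equation}
This is clear if $t>1/2$, since $\kappa\le\capa(MB)$. Suppose that $t\le1/2$. The function $f:=(e-t)_+\chi_{2B}$ coincides with $(e-t)_+$ in $MB$, so $\E(f)\le\kappa+2j$. As $f\ge1/2$ in the thick set $E$, we get $2^{-p-1}\capa(B)\le\kappa+2j$. By the choice of $M$,
\begin{equation}\label{kappalow}
\kappa\ge2^{-p-2}\capa(B)\ge8j.
\end{equation}
Let $\eta$ be the potential of $MB$ in $2MB$. By \eqref{flux}, $\kappa=\iint\Phi(De)D\eta\,dJ$. Where the integrand is positive we have $e(x)>e(y)$ and $\eta(x)>\eta(y)$, up to exchanging the variables. In particular $x\in2MB$ and $y\notin MB$. The pairs with $x\in2B$ contribute at most $2j$. For the others, $e(y)<e(x)\le t$. H\"older's inequality and \eqref{level} then give
\[
\kappa\le2j+\E(e\wedge t)^{\frac{p-1}p}\E(\eta)^{\frac1p}\le\frac\kappa4+(t\kappa)^{\frac{p-1}p}\capa(MB)^{\frac1p},
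\]
and \eqref{kappaup} follows. In particular $t>0$.

By \eqref{eonS}, \eqref{level} and \eqref{kappaup}, $\capa(S,U)\le Ct^{1-p}\kappa\le C\capa(MB)$. Hence
\[
\capa(2MB)\le\capa(S,U)+\capa(MB)\le C\capa(MB).
\]
Since $B$ is arbitrary, this is the first inequality in \eqref{C1}. Iterating it, we have $\capa(MB)\le C\capa(B)$. If $t\le1/2$, then \eqref{kappaup} and \eqref{kappalow} give $t\ge c$. In all cases, therefore, $e\ge c_1>0$ in $S$.

Let now $A:=8M$ and let $u$ be as in the statement. Comparing $u$ with the potential of $\{u\ge1\}\cap B$ gives $u\ge c_1$ in $S$. Let $B'$ be a ball of radius $r$ whose center is at distance $4r$ from that of $B$. Then $B'\subset S$, $4MB'\subset AB$ and $2B\subset2MB'\setminus2B'$. Comparing $u$ with $c_1$ times the potential of $B'$ in $4MB'$ gives $u\ge c_0:=c_1^2$ in $2B$.

It remains to prove the second inequality in \eqref{C1}. Let $E\subset B$ be arbitrary, and let $e$ now be its potential in $4B$. Then $1-e$ is non-negative, superharmonic in $B^c$, and equal to $1$ outside $4B$. We apply the property just proved along radial chains of balls of radius $r/A$, with centers outside $2B$, starting from $\partial(5B)$. After boundedly many steps we obtain $1-e\ge c$ outside $2B$. Thus $(e-1+c)_+/c$ is a competitor for $\capa(E,2B)$, and its energy is at most $c^{-p}\capa(E,4B)$.
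\end{proof}

\subsection{The Poincar\'e inequality}

\begin{proposition}\label{poinprop}
Condition \eqref{C2} holds, with $A$ as in Proposition \ref{doubprop}.
\end{proposition}

\begin{proof}
We may assume that $\E_{AB}(f)<\infty$. Replacing $f$ by $1-f$ if necessary, we may also assume that $E:=\{f\le1/2\}\cap B$ is thick in $B$. The potential $e$ of $E$ in $AB$ satisfies $e\ge c_0$ in $B$, by Proposition \ref{doubprop}. Set
\[
g:=(2f-1)_+\wedge1,\qquad\varphi:=(e+g-1)_+.
\]
Then $0\le\varphi\le e$ and $\varphi=0$ in $E$. It follows that $\varphi\in\W_0(AB\setminus E)$, and so $\langle Le,\varphi\rangle=0$.

On $AB\times AB$, inequality \eqref{num1} gives $\Phi(De)D\varphi\ge c|D\varphi|^p-C|Dg|^p$. If $x\in AB$ and $y\notin AB$, then $\Phi(De)D\varphi=e(x)^{p-1}\varphi(x)\ge|D\varphi|^p$. Therefore $\E(\varphi)\le C\E_{AB}(f)$. Since $\varphi=e\ge c_0$ in $\{f\ge1\}\cap B$, we conclude that $\capa(\{f\ge1\}\cap B,AB)\le C\E_{AB}(f)$. By \eqref{C1}, we can replace $AB$ by $2B$ on the left-hand side.
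\end{proof}

\subsection{Non-concentration}

\begin{proposition}\label{tailprop}
Condition \eqref{C3} holds.
\end{proposition}

\begin{proof}
All balls in this proof are concentric. Fix $Z\subset B_{2r}^c$ and put $\nu:=J(\cdot,Z)$, which is finite on $B_r$. For $t\le r$, let $v_t$ be harmonic in $B_t$ and equal to $\chi_Z$ outside. Define
\[
\bar v_t:=v_t-\chi_Z\in\W_0(B_t),\qquad h(t):=\sup_{B_{t/2}}v_t.
\]
By comparison, $v_t$ and $h(t)$ are non-decreasing in $t$. For $\varphi\in\W_0(B_t)$, subtracting the equation for $v_t$ gives
\[
\langle L\bar v_t,\varphi\rangle=2\int_{B_t}\big(v_t^{p-1}+(1-v_t)^{p-1}\big)\varphi\,d\nu.
\]
Thus, if $\varphi\ge0$,
\begin{equation}\label{source}
c\int\varphi\,d\nu\le\langle L\bar v_t,\varphi\rangle\le4\int\varphi\,d\nu.
\end{equation}

\emph{Step 1.} We show that
\begin{align}
h(t)^{p-1}&\le C\,\frac{\nu(B_t)}{\capa(B_t)}&&\text{for }t\le r,\label{hup}\\
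\nu(E)&\le Ch(4t)^{p-1}\capa(E,B_{2t})&&\text{for $t\le r/4$ and }E\subset B_t.\label{hlow}
\end{align}
By \eqref{H}, $v_t\ge m:=h(t)/H$ in $B_{t/2}$. Taking $\varphi=\bar v_t\wedge m$ in \eqref{source} gives $m^p\capa(B_{t/2})\le\E(\varphi)\le4m\nu(B_t)$. This implies \eqref{hup}.

For \eqref{hlow}, take any $k>h(4t)$, so that $\bar v_{2t}\le k$. Let $e$ be the potential of $E$ in $B_{2t}$, and let $\varphi:=(2ke-\bar v_{2t})_+$. Then $\varphi\ge k$ in $E$. Inequality \eqref{num1}, with $a=-D\bar v_{2t}$ and $b=2kDe$, gives $\Phi(D\bar v_{2t})D\varphi\le Ck^p|De|^p$. By \eqref{source}, $k\nu(E)\le Ck^p\capa(E,B_{2t})$, and we let $k\downarrow h(4t)$.

\emph{Step 2.} We show that there is $\vartheta\in(0,1)$ such that
\begin{equation}\label{hdecay}
h(\vartheta t_0)\le\tfrac12h(t_0)\qquad\text{whenever $t_0\le r$ and }h(t_0)\le\tfrac12.
\end{equation}
Write $h:=h(t_0)$ and suppose that $h(\vartheta t_0)>h/2$, with $\vartheta$ to be chosen. Setting $m:=h/(2H)$, we have
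\[
m\le v_t\le h\quad\text{in $B_{t/2}$, for all }t\in[\vartheta t_0,t_0].
\]
Take two radii $t'\le t/8$ in this interval, and let
\[
u:=v_{t'},\qquad w:=\frac{v_t-m}{1-m},\qquad\varphi:=(u-w)_+\chi_{B_{t'}}.
\]
The function $w$ is harmonic in $B_t$. It is non-negative in $B_{t/2}$, equal to $1$ in $Z$, and at least $-2m$ everywhere. Hence $0\le\varphi\le\bar v_{t'}\le h$ and $\varphi\in\W_0(B_{t'})$. Moreover, $\varphi=(u-w)_+$ in the whole of $U:=B_{t/2}\cup Z$.

We have $\langle Lu-Lw,\varphi\rangle=0$. If $\varphi(x)>0$ and $y\notin U$, then $Du=u(x)\ge0$ and $Dw\le h+2m\le2h$. Consequently,
\[
\iint_{U\times U}\big(\Phi(Du)-\Phi(Dw)\big)D\varphi\,dJ\le Ch^pJ(B_{t'},B_{t/2}^c).
\]
By Lemma \ref{numlem}, with $a=Du$ and $b=-Dw$, the integrand is non-negative. We use \eqref{num2} on $B_{t/2}\times B_{t/2}$, and the bound $\varphi\le h$ for the remaining pairs. For every $\eta>0$ this gives
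\[
\E(\varphi)\le\eta\,\E(\bar v_{t'})+C_\eta h^pJ(B_{t'},B_{t/2}^c).
\]
By \eqref{source} and \eqref{hlow}, $\E(\bar v_{t'})\le4h\nu(B_{t'})\le Ch^p\capa(B_{t'})$. In view of \eqref{O}, the set $G:=\{\varphi>m/4\}$ therefore satisfies
\begin{equation}\label{Gsmall}
\capa_{B_{t'}}(G)\le\omega(t/t')\capa(B_{t'}),
\end{equation}
where $\omega(\lambda)\to0$ as $\lambda\to\infty$, and $\omega$ depends only on $n$, $p$, $H$ and $M(\cdot)$. In $B_{t'}\setminus G$ we have $w\ge u-m/4$ and $u\le1/2$. Hence
\begin{equation}\label{stair}
v_t=m+(1-m)w\ge u+m(1-u)-\frac m4\ge v_{t'}+\frac m4\qquad\text{in }B_{t'}\setminus G.
\end{equation}

Fix an integer $N>8H$. We apply this to consecutive pairs of radii $t_0>t_1>\dots>t_N=\vartheta t_0$, obtaining sets $G_1,\dots,G_N$. By \eqref{Gsmall} and Lemma \ref{changelem},
\[
\capa_{B_{t_N}}(G_k)\le C\Big(\frac{t_k}{t_N}\Big)^{2\beta}\omega\Big(\frac{t_{k-1}}{t_k}\Big)\capa(B_{t_N}).
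\]
We choose the ratios $t_{k-1}/t_k\ge8$ successively for $k=N,N-1,\dots,1$, so large that the right-hand side is at most $\capa(B_{t_N})/(2N)$. This determines $\vartheta$. The set $B_{t_N}\setminus\bigcup_kG_k$ then has positive capacity, and hence positive measure. On this set \eqref{stair} gives $v_{t_0}\ge Nm/4>h$. This contradiction proves \eqref{hdecay}.

\emph{Step 3.} By \eqref{hup} and \eqref{O}, $h(t)\le1/2$ for $t\le cr$. Iterating \eqref{hdecay} and using the monotonicity of $h$, we find $\gamma>0$ such that $h(t)^{p-1}\le C(t/r)^\gamma h(r)^{p-1}$ for all $t\le r$. Together with \eqref{hlow} for $t=\rho$ and \eqref{hup} for $t=r$, this is \eqref{C3}.
\end{proof}

\section{Regularity of minimizers}\label{sufsec}

We now work under the hypotheses of Theorem \ref{minthm}, and $u$ is a minimizer in $\Omega$. Energies, capacities and tails always refer to $J$. We may assume that $\gamma\le\sigma$. For $k\in\R$ and $M>0$, the functions $\pm(u-k)/M$ are again minimizers, with $\F$ replaced by $\F/M$.

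Minimality will be used through the inequality
\begin{equation}\label{minimal}
\iint\big(|Du|^p-|Du-D\varphi|^p\big)\,dJ'\le2\|F\|_\infty|\{\varphi\ne0\}|\qquad\text{for }\varphi\in\W_0(\Omega).
\end{equation}
Since \eqref{C3} is an inequality between measures in the variable $Z$, it implies
\begin{equation}\label{C3f}
\iint_{E\times B_{2r}^c}|f(y)|^{p-1}\,dJ\le C_0\Big(\frac\rho r\Big)^\gamma\Tail(f;B_r)^{p-1}\capa(E,B_{2\rho})
\end{equation}
for every $f$, whenever $E\subset B_\rho$ and $\rho\le r/4$.

\subsection{Two energy inequalities}

The first is a Caccioppoli inequality in which an obstacle $\psi$ replaces the cut-off function. The second term on its left-hand side corresponds to the additional term in the De Giorgi classes of \cite{C17}.

\begin{lemma}\label{cacclem}
Let $U\subset\Omega$, $k\in\R$, and $\psi\ge0$ with $\E_U(\psi)<\infty$. Set $\varphi:=((u-k)_+-\psi)_+\chi_U$, and assume that $\iint_{U\times U^c}\varphi(x)^p\,dJ<\infty$. Then
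\begin{multline*}
\E_U(\varphi)+\iint_{U\times U^c}\varphi(x)(u(y)-k)_-^{p-1}\,dJ\\
\le C\left[\E_U(\psi)+\iint_{U\times U^c}\varphi(x)(u(y)-k)_+^{p-1}\,dJ+\|F\|_\infty|\{\varphi>0\}|\right].
\end{multline*}
\end{lemma}

\begin{proof}
We have $\varphi\in\W_0(U)$, and $\varphi=(u-k-\psi)_+$ in $U$. By \eqref{num1}, on $U\times U$ the integrand in \eqref{minimal} is at least $c|D\varphi|^p-C|D\psi|^p$.

Let $\varphi(x)>0$ and $y\notin U$, and note that $\varphi(x)\le u(x)-k$. If $u(y)\le k$, then $Du\ge\varphi(x)$, and the integrand is at least $(Du)^{p-1}\varphi(x)\ge(u(y)-k)_-^{p-1}\varphi(x)$. If $u(y)>k$, the integrand equals
\[
p\int_0^{\varphi(x)}\Phi(Du-\tau)\,d\tau\ge-p\,(u(y)-k)^{p-1}\varphi(x).
\]
We insert these bounds in \eqref{minimal} and apply \eqref{comparable} to each term.
\end{proof}

The second is a logarithmic estimate. Since no equation is available, we use a competitor suggested by the hidden convexity of the energy; see \cite{BF14}.

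\begin{lemma}\label{loglem}
Let $u\ge0$ in $4B\subset\Omega$, and let $\eps>0$ satisfy $\eps\ge\Tail(u_-;2B)+\F(r)$. Then
\[
\E_B\big(\log(u\vee\eps)\big)\le C\capa(B).
\]
\end{lemma}

\begin{proof}
Let $\eta$ be the potential of $B$ in $2B$. Set $v:=(u^p+\eps^p\eta^p)^{1/p}$ in $4B$, and $v:=u$ elsewhere. Then $0\le v-u\le\eps\eta$. By the triangle inequality for the $\ell^p$ norm in $\R^2$,
\[
|Dv|^p-|Du|^p\le\eps^p|D\eta|^p\qquad\text{on }4B\times4B.
\]
In particular $v-u\in\W_0(2B)$. For $x\in2B$ and $y\notin4B$,
\[
|Dv|^p-|Du|^p=p\int_{u(x)}^{v(x)}\Phi(\tau-u(y))\,d\tau\le C\big(\eps^p|D\eta|^p+\eps\,u_-(y)^{p-1}\big).
\]
In $B$ we have $v=G(u)$, with $G(\tau):=(\tau^p+\eps^p)^{1/p}$. Here $0\le G'\le1$, and $1-G'(\tau)\ge c(\eps/\tau)^p$ for $\tau\ge\eps$. Let $0\le a<b$, and put $a':=a\vee\eps$, $b':=b\vee\eps$. By H\"older's inequality,
\begin{align*}
(b-a)^p-(G(b)-G(a))^p&\ge(b-a)^{p-1}\int_a^b(1-G')\,d\tau\\
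&\ge c\eps^p(b'-a')^{p-1}\int_{a'}^{b'}\frac{d\tau}{\tau^p}\ge c\eps^p\Big(\log\frac{b'}{a'}\Big)^p.
\end{align*}
Inserting the three bounds in \eqref{minimal}, with $\varphi=u-v$, we get
\[
\eps^p\E_B\big(\log(u\vee\eps)\big)\le C\Big[\eps^p\capa(B)+\eps\Tail(u_-;2B)^{p-1}\capa(2B)+\|F\|_\infty|2B|\Big].
\]
The claim follows from \eqref{C1} and \eqref{V}.
\end{proof}

\subsection{Local boundedness}

The next proposition is the core of the section. The exponent $\beta$ is that of Lemma \ref{changelem}.

\begin{proposition}\label{DGprop}
For every $T\ge1$ there is $\delta>0$ with the following property. Suppose that $4B\subset\Omega$, $\F(r)\le T$, and
\begin{gather}
\E_{3B}(u_+)\le T\capa(B),\label{DG1}\\
\Tail(u_+;B_\ell(z))^{p-1}\le T(r/\ell)^{2\beta}\qquad\text{for all $z\in2B$ and }\ell\le r/4,\label{DG2}\\
\capa_{3B}(\{u>0\})\le\delta\capa(B).\label{DG3}
\end{gather}
Then $u\le1$ in $B$.
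\end{proposition}

\begin{proof}
In this proof $C$ may depend on $T$. Fix $q\ge2$ with $(q-1)\gamma\ge2\beta+1$, and let $\eps\le1/(16A)$ be a small number to be chosen. For $j\ge0$, set
\[
w_j:=(u-1+2^{-j})_+,\qquad R_j':=(1+2^{-j})r,\qquad\ell_j:=\eps^{j+1}r,\qquad\rho_j:=\eps^{q(j+1)}r.
\]
Note that $16A\rho_j\le\ell_j$. Let $B^j$ be the ball of radius $R'_j$ concentric with $B$, and put $Y_j:=\E_{B^j}(w_j)$. Consider the statement
\begin{equation}\tag{$S_j$}
\{w_j>0\}\text{ is thin in every ball of radius $\rho_j$ centered in }B_{R'_j-\ell_j}.
\end{equation}

\emph{Step 1.} We show that $(S_j)$ implies
\begin{equation}\label{gain}
Y_{j+1}\le C(2^p\eps)^{j+1}Y_j,
\end{equation}
with $C$ independent of $\eps$ and $j$. Write $\ell=\ell_j$ and $\rho=\rho_j$. Cover $B_{R'_j-\ell}$ by the balls $Q$ of radius $\rho$ centered at a maximal $\rho$-separated subset of it. The balls $AQ$ lie in $B^j$ and have bounded overlap. By Lemma \ref{mazlem}(i),
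\begin{equation}\label{sumN}
\Nn_Q(w_j)\le C\E_{AQ}(w_j),\qquad\sum_Q\Nn_Q(w_j)\le CY_j.
\end{equation}

The annulus $B^j\setminus B^{j+1}$ contains at least $(2\eps)^{-j-1}/6$ disjoint annuli of width $3\ell$. One of them, say $S^*=B_{t+2\ell}\setminus B_{t-\ell}$, satisfies $\E_{S^*}(w_j)\le6(2\eps)^{j+1}Y_j$. Let $S:=B_{t+\ell}\setminus B_t$. If $Q$ meets $S$, then $AQ\subset S^*$. Let $\psi$ be the maximum of the functions given by Lemma \ref{mazlem}(ii) for $w_j$ and these balls. Then
\begin{equation}\label{psi}
\psi\ge w_j\text{ in }S,\qquad\psi=0\text{ outside }S^*,\qquad\E(\psi)\le C(2\eps)^{j+1}Y_j.
\end{equation}

We apply Lemma \ref{cacclem} with $U:=B_{t+\ell}$ and $\varphi:=(w_{j+1}-\psi)_+\chi_U$. This function vanishes outside $B_t$ and equals $w_{j+1}$ in $B^{j+1}$. If $Q=B_\rho(z)$ meets $B_t$, then $2Q\subset B_{\ell/2}(z)\subset U$. Thus $J(E,U^c)\le\capa_Q(E)$ for $E\subset Q$, and the integrability required in Lemma \ref{cacclem} follows from Lemma \ref{mazlem}(iii) and \eqref{sumN}.

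To estimate the last two terms in that lemma, consider the measure
\[
\mu(E):=\iint_{E\times U^c}u_+(y)^{p-1}\,dJ+\|F\|_\infty|E|.
\]
Let $Q$ meet $B_t$, and let $E\subset Q$. By \eqref{C3f} with radii $\rho$ and $\ell/4$, \eqref{DG2}, \eqref{V} and the choice of $q$,
\[
\mu(E)\le C\Big[\Big(\frac\rho\ell\Big)^\gamma\Big(\frac r\ell\Big)^{2\beta}+\Big(\frac\rho r\Big)^\sigma\Big]\capa_Q(E)\le C\eps^{j+1}\capa_Q(E).
\]
On $\{\varphi>0\}$ we have $w_j>2^{-j-1}$, so that $\varphi\vee1\le2^{(j+1)p}w_j^p$. Therefore
\[
Y_{j+1}\le\E_U(\varphi)\le C\E(\psi)+C2^{(j+1)p}\int_{B_t}w_j^p\,d\mu.
\]
Now \eqref{gain} follows from \eqref{psi}, Lemma \ref{mazlem}(iii) and \eqref{sumN}.

We fix $\eps$ so small that \eqref{gain} gives $Y_{j+1}\le2^{-j-1}Y_j$. Thus, if $(S_0),\dots,(S_{j-1})$ hold, then
\begin{equation}\label{Ydecay}
Y_j\le2^{-j(j+1)/2}\,T\capa(B).
\end{equation}

\emph{Step 2.} We verify $(S_j)$ for all $j$. Assume $(S_0),\dots,(S_j)$. Let $Q'\subset Q$ be concentric balls of radii $\rho_{j+1}$ and $\rho_j$, centered in $B^{j+1}$. By Lemmas \ref{changelem} and \ref{mazlem}(i), and by \eqref{Ydecay},
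\[
\capa_{Q'}(\{w_{j+1}>0\})\le C\capa_Q(\{w_j>2^{-j-1}\})\le C2^{jp}Y_j\le C^{j+1}2^{-j(j+1)/2}\capa(Q'),
\]
where $C$ now depends on the fixed $\eps$. This gives $(S_{j+1})$ as soon as $j\ge j_0$, for some $j_0$ independent of $\delta$. The finitely many statements $(S_0),\dots,(S_{j_0})$ follow from \eqref{DG3} and Lemma \ref{changelem}, if $\delta$ is small.

Hence \eqref{sumN} and \eqref{Ydecay} hold for every $j$. Since $\{u>1\}=\{w_j>2^{-j}\}$, subadditivity gives
\[
\capa(\{u>1\}\cap B,4B)\le\sum_Q\capa_Q(\{w_j>2^{-j}\})\le C2^{jp}Y_j\longrightarrow0.
\]
By \eqref{standing}, $u\le1$ in $B$.
\end{proof}

\begin{corollary}\label{boundcor}
The minimizer $u$ is locally bounded in $\Omega$.
\end{corollary}

\begin{proof}
Let $3AB\subset\Omega$, and choose $k_0$ such that $\{u\le k_0\}\cap3B$ has positive measure, and hence positive capacity. Applying \eqref{C2} to $(u-k_0)/(k-k_0)$ shows that $\capa_{3B}(\{u\ge k\})\to0$ as $k\to\infty$. By Lemma \ref{mazlem}(i), there is $k_1$ such that $w:=(u-k_1)_+$ has $\Nn_{3B}(w)<\infty$.

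Let $Q=B_\ell(z)$, with $z\in2B$ and $\ell\le r/4$. For $E\subset Q$ we have $J(E,(2Q)^c)\le C(r/\ell)^\beta\capa_{3B}(E)$. Since $w(y)^{p-1}\le1+2^pw(x)^p+2^p|Du|^p$, Lemma \ref{mazlem}(iii) gives
\[
\Tail(w;Q)^{p-1}\le1+\frac{C(r/\ell)^{2\beta}}{\capa(B)}\Big(\Nn_{3B}(w)+\iint_{\Cc_\Omega}|Du|^p\,dJ\Big).
\]
Thus all the functions $u-k$ with $k\ge k_1$ satisfy \eqref{DG1} and \eqref{DG2} with the same finite $T\ge\F(r)$. For large $k$ they also satisfy \eqref{DG3}. Hence $u$ is bounded above in $B$. The same argument applies to $-u$.
\end{proof}

For bounded functions, Proposition \ref{DGprop} takes a simpler form.

\begin{corollary}\label{DGcor}
For every $T\ge1$ there is $\delta>0$ with the following property. If $u\le T$ in $8B\subset\Omega$, $\Tail(u_+;4B)+\F(r)\le T$, and $\capa_{3B}(\{u>0\})\le\delta\capa(B)$, then $u\le1$ in $B$.
\end{corollary}

\begin{proof}
Let $\eta$ be the potential of $3B$ in $4B$, and apply Lemma \ref{cacclem} with $U=8B$, $k=0$ and $\psi=T(1-\eta)$. Then $\varphi\le T\chi_{4B}$ and $\varphi=u_+$ in $3B$, so $\E_{3B}(u_+)\le CT^p\capa(B)$.

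Let $z\in2B$ and $\ell\le r/4$. The points $y\in8B$ contribute at most $T^{p-1}$ to $\Tail(u_+;B_\ell(z))^{p-1}$. By \eqref{C3f} on $B_r(z)\subset4B$, the other points contribute at most $C\Tail(u_+;4B)^{p-1}$. Hence Proposition \ref{DGprop} applies, with $CT^p$ in place of $T$.
\end{proof}

\subsection{H\"older continuity}

Set $A_1:=24A$. The following growth lemma is the main tool for the rest of the section.

\begin{lemma}\label{growthlem}
For every $\tau\in(0,1]$ there is $\eps\in(0,1/4)$ with the following property. If $u\ge0$ in $A_1B\subset\Omega$, $t\ge0$, and $\capa_B(\{u\ge t\})\ge\tau\capa(B)$, then
\[
\eps t\le\inf_{2B}u+\Tail\big(u_-;\tfrac12A_1B\big)+\F(A_1r).
\]
\end{lemma}

\begin{proof}
We may assume that $t=1$ and that the last two terms add up to at most $\eps$. Apply Lemma \ref{loglem} on $6AB$, and then \eqref{C2} on $6B$ to the function $\log(u\vee\eps)/\log(2\eps)$. We obtain
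\[
\min\big\{\capa_{6B}(\{u\ge1\}),\capa_{6B}(\{u\le2\eps\})\big\}\le C|\log(2\eps)|^{-p}\capa(B).
\]
The first capacity is at least $c\tau\capa(B)$. Hence, for small $\eps$, the bound holds for the second one.

The minimizer $v:=2-u/\eps$ satisfies $v\le2$ in $16B$ and $v_+\le2+u_-/\eps$ everywhere. Since $u_-$ vanishes in $A_1B$, we have $\Tail(v_+;8B)\le C$. Thus, for small $\eps$, Corollary \ref{DGcor} applies to $v$ on the ball $2B$, with $T$ independent of $\eps$. It gives $v\le1$, that is $u\ge\eps$, in $2B$.
\end{proof}

\begin{proof}[Proof of \eqref{holder}]
Let $r_j:=\vartheta^jr$, with $\vartheta\le1/(2A_1)$ to be chosen. Denote by $m_j$ and $M_j$ the infimum and the supremum of $u$ in $B_{2r_j}$, and set
\[
\omega_j:=M_j-m_j,\qquad d_j:=\dist(u,[m_j,M_j]),\qquad T_j:=\Tail(d_j;B_{r_j})+\F(r_j).
\]
One of the functions $u-m_j$ and $M_j-u$ is at least $\omega_j/2$ on a set which is thick in $B_{r_{j+1}}$. Its infimum in $B_{2r_{j+1}}$ is at most $\omega_j-\omega_{j+1}$. Its negative part is bounded by $d_j$, which vanishes in $B_{2r_j}$. Lemma \ref{growthlem} with $\tau=1/2$, and \eqref{C3f}, give
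\[
\omega_{j+1}\le\Big(1-\frac\eps2\Big)\omega_j+C_1\vartheta^{\gamma/p}T_j.
\]
Since $d_{j+1}\le\omega_j+d_j$, inequality \eqref{C3f} also gives
\[
T_{j+1}\le C_1\omega_j+C_1\vartheta^{\gamma/p}T_j.
\]
Here $C_1$ does not depend on $\vartheta$. Let $\lambda:=\eps/(4C_1)$. For small $\vartheta$ we obtain
\[
\omega_{j+1}+\lambda T_{j+1}\le(1-\eps/4)(\omega_j+\lambda T_j).
\]
Estimate \eqref{holder} follows by iteration.
\end{proof}

\subsection{Harnack inequality}

We first bound the tail of the positive part by the supremum.

\begin{lemma}\label{taillem}
If $u\ge0$ in $4B\subset\Omega$, then
\[
\Tail(u_+;B)\le C\Big(\sup_Bu+\Tail(u_-;2B)+\F(r)\Big).
\]
\end{lemma}

\begin{proof}
Let $M$ be any number larger than the sum in brackets, and let $\eta$ be the potential of $B$ in $\frac32B$. Apply Lemma \ref{cacclem} to $-u$, with $U=2B$, $k=-2M$ and $\psi=2M(1-\eta)$. Then $M\chi_B\le\varphi\le2M\chi_{\frac32B}$, and therefore
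\begin{multline*}
M\iint_{B\times U^c}(u(y)-2M)_+^{p-1}\,dJ\\
\le C\Big[M^p\E(\eta)+M\iint_{\frac32B\times U^c}(2M+u_-(y))^{p-1}\,dJ+\|F\|_\infty|2B|\Big].
\end{multline*}
By Lemma \ref{changelem}, both $\E(\eta)$ and $J(\frac32B,U^c)$ are at most $C\capa(B)$. The right-hand side is thus at most $CM^p\capa(B)$. Hence $\Tail(u_+;B)\le CM$.
\end{proof}

\begin{proof}[Proof of \eqref{harnack}]
Set
\[
\Theta:=\Tail(u_-;B_{2r})+\F(r),\qquad m:=\inf_{B_r}u+\Theta,\qquad r_*:=\frac r{4A_1}.
\]
Let $x\in B_{3r/2}$. Since $u_-$ vanishes in $B_{4r}$, inequality \eqref{C3f} on $B_{r/2}(x)$ gives
\begin{equation}\label{negtail}
\Tail(u_-;B_\rho(x))\le C\Theta\qquad\text{for }\rho\le r/8.
\end{equation}
Lemma \ref{growthlem} with $\tau=1$ then yields
\[
\inf_{B_\rho(x)}u\le C\Big(\inf_{B_{2\rho}(x)}u+\Theta\Big)\qquad\text{for }\rho\le r_*.
\]
We iterate this inequality, first doubling the radius until it exceeds $r_*$, and then moving a ball of radius $r_*$ along a segment to any point of $B_r$. We obtain a constant $N>0$ such that
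\begin{equation}\label{polyn}
\inf_{B_\rho(x)}u\le C(r/\rho)^Nm\qquad\text{for $x\in B_{3r/2}$ and }\rho\le r_*.
\end{equation}

Let $d(x):=\dist(x,\partial B_{3r/2})$ and $\Xi:=\sup_{B_{3r/2}}d^Nu$. This number is finite by Corollary \ref{boundcor}, and we may assume that it is positive. Since $d\ge r/2$ in $B_r$, it suffices to prove that $\Xi\le Cr^Nm$.

Choose a Lebesgue point $x_1\in B_{3r/2}$ of $u$ such that $M:=u(x_1)$ satisfies $d(x_1)^NM\ge\Xi/2$. If $M\le\Theta$, we are done. Otherwise, let $Q$ be the ball with center $x_1$ and radius $\rho:=d(x_1)/(32A_1)$, so that $3\rho\le r_*$. In $8Q$ we have $d\ge d(x_1)/2$, and hence $u\le2^{N+1}M$. By Lemma \ref{taillem} and \eqref{negtail}, $\Tail(u_+;4Q)\le CM$.

The minimizer $4u/M-1$ therefore satisfies the first two hypotheses of Corollary \ref{DGcor} on $Q$, with $T=C$. It does not satisfy the conclusion, because its value at the Lebesgue point $x_1$ is $3$. Consequently,
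\[
\capa_{3Q}(\{u>M/4\})>\delta\capa(Q)\ge c\capa(3Q).
\]
By Lemma \ref{growthlem} on $3Q$, \eqref{negtail} and \eqref{polyn},
\[
M\le C\Big(\inf_{3Q}u+\Theta\Big)\le C\big(r/d(x_1)\big)^Nm.
\]
Thus $\Xi\le Cr^Nm$. The proof of Theorem \ref{minthm} is complete.
\end{proof}

\begin{proof}[Proofs of Theorems \ref{charthm} and \ref{stabthm}]
By Propositions \ref{doubprop}, \ref{poinprop} and \ref{tailprop}, conditions \eqref{O} and \eqref{H} imply \eqref{C1}, \eqref{C2} and \eqref{C3}.

Conversely, assume the latter three conditions. Estimate \eqref{harnack}, with $J'=J$ and $F=0$, gives \eqref{H} by means of a chain of balls of radius $r/4$. For $M\ge16$, condition \eqref{C3} with radii $2r$ and $Mr/2$ gives
\[
J(2B,(MB)^c)\le C_0(4/M)^\gamma\capa(2B)\le CM^{-\gamma}\capa(B),
\]
which implies \eqref{O}. This proves Theorem \ref{charthm}.

Under \eqref{comparable}, all energies and capacities change at most by the factor $\Lambda$. Hence the three conditions pass from $J$ to $J'$, and Theorem \ref{stabthm} follows.
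\end{proof}

\section{Applications to kernels of order $s$}\label{appsec}

We now check that, under \eqref{K1} and \eqref{K2}, only the non-concentration condition is in question, and that it suffices to test it on balls. We write $[f]_U$ for the Gagliardo seminorm in $W^{s,p}(U)$, and $[f]$ when $U=\R^n$. We use two standard facts \cite[Lemma 5.3 and Theorem 5.4]{DPV12}. Multiplication by a Lipschitz cut-off function is bounded on $W^{s,p}(\R^n)$, and there is a bounded extension from $W^{s,p}(B_1)$ to $W^{s,p}(\R^n)$.

\begin{proof}[Proof of Theorem \ref{explthm}]
Put $g_t(x):=t^{-n}\int_{B_{3t}(x)}|f(x)-f(z)|^p\,dz$. If $t\le|x-y|<2t$, averaging the triangle inequality over $z\in B_t(x)$ gives $|Df|^p\le C(g_t(x)+g_t(y))$. Summing over dyadic $t$, and using \eqref{K1} and the symmetry of $J$, we get
\begin{equation}\label{Eup}
\E(f)\le C\sum_tt^{-sp}\int g_t\,dx\le C[f]^p.
\end{equation}
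If $f$ vanishes outside $4B$, then by \eqref{K2}
\begin{equation}\label{Elow}
r^{-sp}\|f\|_{L^p}^p+[f]^p\le C[f]_{8B}^p\le C\E(f).
\end{equation}
These two inequalities give \eqref{standing}, the comparability of $\capa(B)$ with $r^{n-sp}$, and \eqref{V} with $\sigma=sp$. After multiplication by a cut-off function they also give \eqref{C1}. Condition \eqref{O} now follows from \eqref{K1}.

To prove \eqref{C2}, we may assume that $0\le f\le1$. Replacing $f$ by $1-f$ if necessary, we may also assume that its mean $\bar f$ over $B$ is at most $1/2$. By Jensen's inequality, $\|f-\bar f\|_{L^p(B)}\le Cr^s[f]_B$. Hence $f-\bar f$ extends from $B$ to a function $g$ supported in $2B$ with $[g]\le C[f]_B$. Since $g\ge1/2$ in $\{f\ge1\}\cap B$, \eqref{Eup} and \eqref{K2} give $\capa_B(\{f\ge1\})\le C\E_{\Lambda_0B}(f)$.

By Theorem \ref{charthm}, the Harnack inequality is therefore equivalent to \eqref{C3}. Taking $E=B_\rho$ in \eqref{C3} gives \eqref{crit}.

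Conversely, assume \eqref{crit}. We argue as in the proof of the trace inequality of Adams; see \cite{Maz}. Let $E\subset B_\rho$, $\rho\le r/4$ and $Z\subset B_{2r}^c$, and set
\[
\nu:=J(\,\cdot\cap B_\rho,Z),\qquad\nu_0:=r^{sp-n}J(B_r,Z).
\]
Then
\begin{equation}\label{morrey}
\nu(B_t(z))\le C\nu_0\,t^{n-sp}(t/r)^\gamma\qquad\text{for all $z\in\R^n$ and }t\le r.
\end{equation}
This is trivial if $t\ge r/8$ or if $B_t(z)$ does not meet $B_\rho$. Otherwise it follows from \eqref{crit} for the balls $B_t(z)\subset B_{r/2}(z)\subset B_r$.

Let $e$ be the potential of $E$ in $B_{2\rho}$, and let $t_i:=2^{2-i}\rho$. If $x\in B_\rho$, then $e$ vanishes on a fixed portion of $B_{t_0}(x)$. Telescoping the means of $e$ over the balls $B_{t_i}(x)$ therefore gives
\[
e(x)\le C\sum_{i\ge0}t_i^{s-n/p}[e]_{B_{t_i}(x)}
\]
at every Lebesgue point in $B_\rho$, and hence $\nu$-a.e. By Fubini's theorem, $\int[e]_{B_t(x)}^p\,d\nu(x)\le[e]^p\sup_z\nu(B_t(z))$. Minkowski's inequality, \eqref{morrey} and \eqref{Elow} now yield
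\[
\nu(E)^{1/p}\le\|e\|_{L^p(\nu)}\le C\nu_0^{1/p}[e]\sum_{i\ge0}(t_i/r)^{\gamma/p}\le C\Big(\nu_0(\rho/r)^\gamma\capa(E,B_{2\rho})\Big)^{1/p}.
\]
This is \eqref{C3}.
\end{proof}

Our first example is the family of truncated kernels listed in \cite[Section 2]{C17}.

\begin{corollary}[\bfseries Truncated kernels]
Let $G=-G$ be a set containing a neighborhood of the origin, and let $K$ be symmetric and comparable to $\chi_G(x-y)|x-y|^{-n-sp}$. The Harnack inequality holds on all small balls if and only if there are $C,\gamma>0$ such that
\begin{equation}\label{Gcond}
|G\cap B_\rho(x)|\le C(\rho/r)^{n-sp+\gamma}|G\cap B_r(x)|
\end{equation}
for all $x\in\R^n$, all small $r$ and all $\rho\le r/4$.
\end{corollary}

\begin{proof}
Conditions \eqref{K1} and \eqref{K2} hold for small $R_0$. If $z\notin B_{2r}(x_0)$ and $t\le r$, then $\int_{B_t(x_0)}K(y,z)\,dy$ is comparable to $|x_0-z|^{-n-sp}|G\cap B_t(x_0-z)|$. Hence \eqref{crit} is equivalent to \eqref{Gcond} for $|x|\ge2r$. If $|x|<2r$ and $r$ is small, then $B_r(x)\subset G$, and \eqref{Gcond} holds for any $\gamma\le sp$.
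\end{proof}

Condition \eqref{Gcond} holds with $\gamma=sp$ when $G$ is a bounded Lipschitz domain. If $sp\le n$, it fails when $G\cap B_{r_j}(x_j)=B_{\rho_j}(x_j)$ along a sequence with $r_j\to0$ and $\rho_j/r_j\to0$.

The second example is a singular kernel. For $p=2$ the result is contained in \cite{BS07}; see also \cite{BC10}.

\begin{corollary}[\bfseries Interactions along the axes]
Let $J$ be comparable to the kernel of the energy
\[
\sum_{i=1}^n\int_{\R^n}\int_\R\frac{|u(x+te_i)-u(x)|^p}{|t|^{1+sp}}\,dt\,dx,
\]
where $e_1,\dots,e_n$ is the standard basis. Then $J$ satisfies the Harnack inequality if and only if $sp>n-1$.
\end{corollary}

\begin{proof}
Condition \eqref{K1} is clear. To get \eqref{K2}, enclose $B$ in a cube, pass from $x$ to $y$ by changing one coordinate at a time, and integrate out the $n-1$ free variables in each term.

A line that meets $B_\rho$, with $\rho\le r/4$, intersects $B_\rho$ in a segment of length at most $2\rho$ and $B_r$ in a segment of length at least $r$. Hence $J(B_\rho,Z)\le C(\rho/r)J(B_r,Z)$ for all $Z\subset B_{2r}^c$. For balls centered at the origin and $Z=\{|y'|<\rho/2,\ 2r<y_n<3r\}$, we also have $J(B_\rho,Z)\ge c(\rho/r)J(B_r,Z)>0$. Thus \eqref{crit} holds if and only if $n-sp+\gamma\le1$, and such a $\gamma>0$ exists exactly when $sp>n-1$.
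\end{proof}

\end{document}
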